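\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\hs}{\mathfrak{h}}
\newcommand{\zz}{\mathfrak{z}}
\newcommand{\ol}{\overline}
\newcommand{\gen}[1]{\langle #1\rangle}

\begin{document}
\title{Virtually compact special groups are conjugacy separable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every virtually compact special group is hereditarily conjugacy separable. This answers a question of Minasyan and Zalesskii, who settled the hyperbolic case. In particular, all groups commensurable with right angled Artin or Coxeter groups are conjugacy separable.

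The proof compares convex-cocompactness in two special cubulations of one group. The comparison yields a hierarchy adapted to a given finite extension, along which we prove that centralizers of torsion elements are cohomologically good.
\end{abstract}
\maketitle

\section{Introduction}
A group is \emph{compact special} if it is the fundamental group of a compact special cube complex in the sense of Haglund and Wise \cite{HW}, and \emph{virtually compact special} if it has a finite index subgroup of this kind. The latter class contains the finitely generated right angled Artin and Coxeter groups and, by Agol's theorem \cite{Agol}, every hyperbolic group acting properly and cocompactly on a CAT($0$) cube complex. Many properties of compact special groups pass to finite extensions for formal reasons. This paper is about one that does not.

An element of a group $G$ is \emph{conjugacy distinguished} if its conjugacy class is closed in the profinite topology. The group is \emph{conjugacy separable} if all its elements are conjugacy distinguished, and \emph{hereditarily conjugacy separable} if all its finite index subgroups are conjugacy separable. Minasyan \cite{M12} proved that compact special groups are hereditarily conjugacy separable. However, a group with this property can have an overgroup of index $2$ which is not conjugacy separable \cite{M17}.

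Minasyan and Zalesskii \cite{MZ} raised the question of whether every virtually compact special group is conjugacy separable, and answered it for hyperbolic groups. The toral relatively hyperbolic case was treated later by Chagas, del R\'io and Zalesskii \cite{CRZ} and by Boggi and Zalesskii \cite{BZ}. For general virtually compact special groups, elements of prime order \cite{MZ} and of prime power order \cite{BZ} were known to be conjugacy distinguished. We answer the question in full.

\begin{thm}\label{thm:main}
Every virtually compact special group is hereditarily conjugacy separable.
\end{thm}

Only a finite index subgroup is assumed to act on a cube complex. The group itself may have no cocompact cubulation, as happens for the $(3,3,3)$ triangle group \cite{Hagen}. The word ``compact'' cannot be omitted: if $F$ is free of rank $2$, then $F\times F$ has finitely generated subgroups which are not conjugacy separable \cite{M17}, and these are fundamental groups of non-compact special cube complexes.

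The first consequence below was known for some classes of groups, such as finite extensions of a product of two free groups \cite{Carvalho}.

\begin{cor}
Any group commensurable with a finitely generated right angled Artin or Coxeter group is hereditarily conjugacy separable.
\end{cor}

A finitely generated Coxeter group acts cocompactly on its Niblo--Reeves cube complex if it has no irreducible affine parabolic subgroup of rank at least $3$ \cite{CMu}, and this action is virtually special \cite{HW-Cox}. We obtain the following statement, which Caprace and Minasyan \cite{CM} proved for even Coxeter groups.

\begin{cor}
A finitely generated Coxeter group with no irreducible affine parabolic subgroup of rank at least $3$ is hereditarily conjugacy separable.
\end{cor}

Our method depends on cocompactness, and we make no claim about the remaining Coxeter groups. Finitely presented conjugacy separable groups have solvable conjugacy problem \cite{Malcev}, so we also get the next result. For partial results on virtual right angled Artin groups see \cite{Crowe}.

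\begin{cor}
The conjugacy problem is solvable in every virtually compact special group.
\end{cor}

We now outline the proof. Elements of infinite order are easily reduced to torsion elements. For these one would like to argue by induction on the order, passing to the centralizer of a power, as in \cite{MZ} and \cite[Cor.~D]{BZ}. The induction needs those centralizers to be cohomologically good and well embedded in the profinite topology. In a hyperbolic group this follows from quasiconvexity. In general they are not convex-cocompact, and most of our work goes into the following theorem.

\begin{thm}\label{thm:torsion}
Let $x$ be an element of finite order in a virtually compact special group $G$. Then $x$ is conjugacy distinguished. Its centralizer $C_G(x)$ is cohomologically good and of type $\mathrm{FP}_\infty$, and every finite index subgroup of $C_G(x)$ is separable in $G$.
\end{thm}

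Let $H\lhd G$ be a compact special subgroup of finite index. Conjugation by $G$ turns one cubulation of $H$ into finitely many, which may have different convex-cocompact subgroups. For example, if $\chi\colon F\to\Z$ is non-zero, then the involution $(f,n)\mapsto(f,\chi(f)-n)$ of $F\times\Z$ moves the hyperplane stabilizer $F$ to a subgroup meeting it in the infinitely generated group $\ker\chi$. The usual hyperplane hierarchy is therefore unsuitable.

In Section~\ref{sec:two} we determine when a subgroup that is convex-cocompact in one special cubulation is convex-cocompact in another. Problems of this type were studied by Fioravanti \cite{Fio} and by Fioravanti, Levcovitz and Sageev \cite{FLS}, and our use of product regions is in the spirit of \cite{BBKL}. In Section~\ref{sec:hier} we construct a hierarchy of $H$ whose groups are convex-cocompact in all of these cubulations at once. The construction adapts ping-pong with large powers, as in \cite{Koberda}, and Wise's pairing of opposite edges of a polygon \cite{Wise}. In Section~\ref{sec:good} we intersect the hierarchy with a centralizer and prove Theorem~\ref{thm:torsion}. Section~\ref{sec:proof} completes the proof of Theorem~\ref{thm:main}.

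\section{Preliminaries}
\subsection{Notation}
We write $C_L(\cdot)$ for centralizers in $L$, $Z(L)$ for the centre of $L$, and $x^L=\{lxl^{-1}\mid l\in L\}$. For subgroups, $K\sim L$ means that $K\cap L$ has finite index in both. A \emph{power} always has non-zero exponent, and two elements are \emph{proportional} if they have a common power.

A CAT($0$) cube complex $X$ is identified with its vertex set, with the combinatorial metric $d$. We denote medians by $m(x,y,z)$, intervals by $I(x,y)$, and the gate projection to a convex subcomplex $Y$ by $\pi_Y$. A hyperplane separates $x$ from $\pi_Y(x)$ if and only if it separates $x$ from $Y$. It separates $\pi_Y(x)$ from $\pi_Y(x')$ if and only if it crosses $Y$ and separates $x$ from $x'$. We shall use the Helly property and two further standard facts. The convex hull of the $R$-neighbourhood of $Y$ lies in its $(R\dim X)$-neighbourhood. At least $d(x,Y)/\dim X$ pairwise disjoint hyperplanes separate $x$ from $Y$.

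\subsection{Special structures}
Let $A=A_\Gamma$ be a finitely generated right angled Artin group. The universal cover of its Salvetti complex has vertex set $A$. Its hyperplanes are transversely oriented and labelled by vertices of $\Gamma$, and crossing hyperplanes have distinct adjacent labels. A \emph{special structure} on a group $H$ is an embedding of $H$ in some such $A$, together with a convex subcomplex $X$ of this cover on which $H$ acts cocompactly. A group is virtually compact special if and only if some finite index subgroup has a special structure \cite{HW}.

A subgroup $B\leqslant H$ is \emph{convex-cocompact} (in $X$) if it acts cocompactly on a convex subcomplex, called a \emph{core} of $B$. It then inherits a special structure. Equivalently, the intervals between points of a $B$-orbit stay in a bounded neighbourhood of that orbit \cite[Thm.~H]{Haglund}. Hence the property is a commensurability invariant, and it may be tested in $X$ or in the whole cover.

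For $\Delta\subseteq\Gamma$, let $\Delta^\perp$ be the set of vertices adjacent to all of $\Delta$. For $x\in X$ we call $P_\Delta(x)=X\cap xA_\Delta$ a \emph{parabolic subcomplex}. These subcomplexes are convex, fall into finitely many $H$-orbits, and have cocompact stabilizers. Each side of the carrier of a hyperplane is parabolic, and $P_{\Delta\cup\Delta^\perp}(x)=P_\Delta(x)\times P_{\Delta^\perp}(x)$.

\begin{lemma}\label{lem:par}
Let $B,B'\leqslant H$ act on convex subcomplexes $Y,Y'$ with at most $m$ and $m'$ orbits of vertices respectively.
\begin{itemize}
\item[(a)] If every hyperplane separating $q$ from $q'$ crosses $Y$, then $d(bq,q')<m$ for some $b\in B$.
\item[(b)] $B\cap B'$ acts on $\pi_Y(Y')$ with at most $mm'$ orbits of vertices. In particular, it is convex-cocompact.
\end{itemize}
\end{lemma}
\begin{proof}
The element $q^{-1}\pi_Y(q)\in A$ does not change when $q$ moves across a hyperplane crossing $Y$, because parallel edges have equal labels. In (a), two vertices of a geodesic from $q$ to $q'$ therefore lie in one $B$-orbit whenever their projections do. So the geodesic meets at most $m$ orbits, which gives (a). In (b), the element $y^{-1}\pi_{Y'}(y)$ is constant on $\pi_Y(Y')$. If $y_2=by_1$ and $\pi_{Y'}(y_2)=b'\pi_{Y'}(y_1)$ with $b\in B$ and $b'\in B'$, it follows that $b=b'$.
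\end{proof}

\begin{lemma}\label{lem:prod}
Let $\Delta_2\subseteq\Delta_1^\perp$. A convex-cocompact subgroup $B$ of $A_{\Delta_1}\times A_{\Delta_2}$ is commensurable with $(B\cap A_{\Delta_1})\times(B\cap A_{\Delta_2})$. Conversely, a product of convex-cocompact subgroups of the two factors is convex-cocompact.
\end{lemma}
\begin{proof}
Projecting a core of $B$ to the subcomplex $A_{\Delta_1}\times A_{\Delta_2}$, we may assume that it is a product. Apply Lemma~\ref{lem:par}(b) to its two factors. For the converse, take a product of cores.
\end{proof}

\subsection{Irreducible elements and centralizers}
An element $a\in A\setminus\{1\}$ is \emph{irreducible} if the support of its cyclic reduction is not a join. The following facts are standard; see \cite{Servatius} and \cite[Sec.~3]{Fio}, where the term is ``label-irreducible''.
\begin{itemize}
\item Each $a\ne1$ is a product of commuting irreducible \emph{components} $a_1,\dots,a_k$, one for each factor in the maximal join decomposition of its support. If $a$ is cyclically reduced with support $\Delta$, then $C_A(a)=\gen{c_1}\times\dots\times\gen{c_k}\times A_{\Delta^\perp}$, where $a_i$ is a power of $c_i$. In particular $C_A(a^n)=C_A(a)$ for $n\neq0$.
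\item Each $a\neq1$ has an \emph{axis}, that is, an invariant combinatorial geodesic line. All axes cross the same set $\ell(a)$ of hyperplanes. For any vertex $y$, these are the hyperplanes separating $a^{-n}y$ from $a^ny$ for all large $n$. A convex subcomplex invariant under a power of $a$ contains an axis of $a$.
\item If $a$ is irreducible, then $\gen a$ acts cocompactly on the convex hull of any axis. If $a,a'$ are irreducible, commute and are not proportional, then $a$ fixes every hyperplane in $\ell(a')$.
\end{itemize}
By Lemma~\ref{lem:prod}, a convex-cocompact subgroup contains a power of each component of each of its elements. An abelian subgroup is thus convex-cocompact if and only if it is virtually generated by irreducible elements. In that case its irreducible elements, taken up to proportionality, form a basis of its rational span.

\begin{lemma}\label{lem:cent}
Let $H$ have a special structure, let $M_1,M_2\leqslant H$ be the centralizers of each other, and put $Z=M_1\cap M_2=Z(M_1)=Z(M_2)$. Then $Z$, $M_1$, $M_2$ and $M_1M_2$ are convex-cocompact. Moreover $M_i\sim Z\times P_i$ with $P_i\leqslant M_i$ convex-cocompact, and $Z,P_1,P_2$ lie in the three factors of a conjugate of a product $A_{\Delta_0}\times A_{\Delta_1}\times A_{\Delta_2}$.
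\end{lemma}
\begin{proof}
After conjugating in $A$, the smallest parabolic subgroup containing $M_2$ is some $A_\Delta$, and its normalizer is $A_\Delta\times A_{\Delta^\perp}$ (see \cite[Sec.~3]{AM}). Project $M_2$ to a directly irreducible factor of $A_\Delta$. By the description of centralizers, the centralizer of the image in this factor is either trivial, or is a cyclic group which contains the image and has an irreducible generator. Let $Z_0$ be the product of these cyclic groups, $\Delta_0$ the union of their supports, $\Delta_1=\Delta^\perp$ and $\Delta_2=\Delta\setminus\Delta_0$. Then $C_A(M_2)=Z_0\times A_{\Delta_1}$ and $M_2\leqslant Z_0\times A_{\Delta_2}$. So $M_1$ is convex-cocompact by Lemma~\ref{lem:par}(b), and by symmetry so is $M_2$. Also $Z=H\cap Z_0$. The rest follows from Lemma~\ref{lem:prod}, with $P_i=M_i\cap A_{\Delta_i}$.
\end{proof}

The lemma applies to every centralizer $M_1$ in $H$. For $s\in H\setminus\{1\}$ put
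\[\zz(s)=Z(C_H(s))=\{z\in H\mid C_H(s)\leqslant C_H(z)\}.\]
This abelian group does not depend on the special structure. In every special structure it is convex-cocompact and contains a power of each component of $s$.

\subsection{Profinite topology}
A subset of $G$ is \emph{separable} if it is closed in the profinite topology. We call a subgroup $L$ \emph{fully separable} if all its finite index subgroups are separable in $G$. Then every subset separable in $L$ is separable in $G$. Bars denote closures in the profinite completion.

A group $K$ is \emph{cohomologically good} if $K\to\widehat K$ induces isomorphisms on cohomology with finite coefficients. Equivalently, for every finite module $V$ and every $q\geqslant1$, each class in $H^q(K,V)$ vanishes on some finite index subgroup \cite[I.2.6]{Serre}. Goodness is a commensurability invariant \cite[Lemma~3.2]{GJZ}.

\begin{prop}\label{prop:known}
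Let $H$ have a special structure and let $B,B'\leqslant H$ be convex-cocompact. Then:
\begin{itemize}
\item[(a)] $H$ is hereditarily conjugacy separable \cite[Cor.~2.1]{M12};
\item[(b)] $B$ is of type $\mathrm{FP}$ and is cohomologically good \cite[Prop.~3.8]{MZ};
\item[(c)] $BB'$ is separable in $H$ \cite[Thm.~A.1]{Reyes} (see also \cite{Shepherd}). In particular, $B$ is fully separable.
\end{itemize}
\end{prop}

The next lemma is a standard consequence of (c); compare \cite{M23}.

\begin{lemma}\label{lem:WZ}
If $B_1,\dots,B_k\leqslant H$ are convex-cocompact and $h_1,\dots,h_k\in H$, then $\bigcap_i\ol{h_iB_i}=\ol{\bigcap_ih_iB_i}$.
\end{lemma}
\begin{proof}
By induction we may take $k=2$. Let $g$ lie in both closures, let $N\lhd H$ have finite index, and put $B_i'=B_i\cap N$. Choose $g_i\in h_iB_i$ with $g\in g_i\ol{B_i'}$. Then $g_1^{-1}g_2\in\ol{B_1'B_2'}\cap H=B_1'B_2'$. So $g_1B_1'$ meets $g_2B_2'$, in an element of $h_1B_1\cap h_2B_2$ congruent to $g$ modulo $\ol N$.
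\end{proof}

\subsection{Criteria for conjugacy separability}
We need two known criteria.

\begin{prop}[{\cite[Thm.~1.5]{MZ}}]\label{prop:prime}
In a residually finite, cohomologically good group of finite virtual cohomological dimension, every element of prime order is conjugacy distinguished.
\end{prop}

\begin{prop}[{\cite[Prop.~2.1]{CZ}}, in the form {\cite[Prop.~2.2]{MZ}}]\label{prop:CZ}
Let $H\lhd G$ be hereditarily conjugacy separable of finite index $m$, and let $x\in G$. If $x$ is conjugacy distinguished in $C_G(x^m)$, and $C_G(x^m)$ is fully separable in $G$, then $x$ is conjugacy distinguished in $G$.
\end{prop}

\section{Comparing two special structures}\label{sec:two}

\begin{thm}\label{thm:two}
Let $X_1,X_2$ be special structures on $H$, and let $S\leqslant H$ be convex-cocompact in $X_1$. Then $S$ is convex-cocompact in $X_2$ if and only if every $X_2$-component of every element of $S$ has a power in $S$.
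\end{thm}

Necessity was noted above. We prove sufficiency by induction on the largest rank of an abelian subgroup of $H$; in rank $0$ the group is trivial. For the rest of the section $S$ satisfies the condition on components, and the theorem is assumed in smaller rank.

A \emph{product region} is a subcomplex $P_\Delta(x)\times P_{\Delta^\perp}(x)$ of $X_2$ with both factors unbounded. Given one, let $K$ be the stabilizer of $P_\Delta(x)$, and put $M_1=C_H(K)$, $M_2=C_H(M_1)$ and $M=M_1M_2$. The groups $M_1,M_2$ are non-trivial and are the centralizers of each other. The group $M$ virtually contains the stabilizer of the region, and it is convex-cocompact in $X_1$ by Lemma~\ref{lem:cent}.

\begin{lemma}\label{lem:SM}
The subgroup $S\cap M$ is convex-cocompact in $X_2$.
\end{lemma}
\begin{proof}
Lemma~\ref{lem:cent} gives $M_i\sim Z\times P_i$ for $X_1$ and $M_i\sim Z\times P_i'$ for $X_2$. By Lemma~\ref{lem:prod} in $X_1$,
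\[S\cap M\sim(S\cap Z)\times(S\cap P_1)\times(S\cap P_2),\qquad S\cap M_i\sim(S\cap Z)\times(S\cap P_i).\]
By the condition on components, $S\cap Z$ is convex-cocompact in $X_2$, and each element of $S\cap(Z\times P_i')$ has a power in $(S\cap Z)\times(S\cap P_i')$. Since $Z$ is finitely generated abelian, it follows that $S\cap M_i\sim(S\cap Z)\times(S\cap P_i')$.

The groups $P_i$ and $P_i'$ embed in $M_i/Z$ with finite index, and the images of $S\cap P_i$ and $S\cap P_i'$ are commensurable. The intersection of the images of $P_i$ and $P_i'$ carries two special structures. Its rank is smaller than that of $H$, because $P_i\times M_{3-i}\leqslant H$. By induction, $S\cap P_i'$ is convex-cocompact in $X_2$. Hence so is $S\cap M\sim(S\cap Z)\times(S\cap P_1')\times(S\cap P_2')$.
\end{proof}

From now on distances are taken in $X_2$. Fix an orbit $\Omega=So\subseteq X_2$. For a convex subcomplex $I\subseteq X_2$ define the $1$-Lipschitz function
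\[\varphi_I(x)=d(\pi_I(x),\Omega).\]
All constants below are independent of $I$.

\begin{lemma}\label{lem:jump}
There is $c$ with the following property. If $r\geqslant1$ and $x,x'\in\Omega$ lie within $r$ of one product region, then there are $x_0,x_0'\in\Omega$, within $cr$ of $x,x'$ respectively, such that $|\varphi_I(x_0)-\varphi_I(x_0')|\leqslant c$.
\end{lemma}
\begin{proof}
Let $Y\subseteq X_1$ be a core of $S$, and let $Y'\subseteq X_1$ be a core of the group $M$ attached to the region. There are finitely many $H$-orbits of product regions, so we may take $Y'$ among the translates of finitely many subcomplexes. Under an equivariant quasi-isometry $X_2\to X_1$, the points $x,x'$ lie within $O(r)$ of both $Y$ and $Y'$, and hence within $O(r)$ of $\pi_Y(Y')$.

By Lemma~\ref{lem:par}(b), $S\cap M$ acts on the connected complex $\pi_Y(Y')$ with a uniformly bounded number of orbits. After translating by an element of $S$, this complex meets a fixed finite set. Then $S\cap M$ is generated by elements of bounded length, so it belongs to a fixed finite list of subgroups. Moreover $x,x'$ lie within $O(r)$ of points $x_0,x_0'\in(S\cap M)o$.

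By Lemma~\ref{lem:SM}, the orbit $(S\cap M)o$ lies in a core $Y_2\subseteq X_2$ of $S\cap M$ with at most $m$ orbits, where $m$ is uniform. A hyperplane separating $\pi_I(x_0)$ from $\pi_I(x_0')$ separates $x_0$ from $x_0'$, so it crosses $Y_2$. Since $\Omega$ is $S$-invariant, Lemma~\ref{lem:par}(a) gives $|\varphi_I(x_0)-\varphi_I(x_0')|<m$.
\end{proof}

\begin{lemma}\label{lem:sub}
For each $\delta>0$ there is $c_\delta$ such that $|\varphi_I(x)-\varphi_I(x')|\leqslant\delta\,d(x,x')+c_\delta$ for all $x,x'\in\Omega$.
\end{lemma}
\begin{proof}
The subgroup $S$ is undistorted. So for some $\lambda$, any $x,x'\in\Omega$ are joined by a \emph{path} $x_0,\dots,x_n$ in $\Omega$ with steps of length at most $\lambda$ and with $n\leqslant\lambda d(x,x')$. It suffices to bound $|\varphi_I(x_0)-\varphi_I(x_n)|$ by $\delta n+c_\delta$ for all paths. The \emph{type} of a path is the set $\Delta$ of labels of the hyperplanes separating the whole path from $I$. We use downward induction on $|\Delta|$.

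Put $p_i=\pi_I(x_i)$. A hyperplane separating $p_0$ from $p_i$ crosses every hyperplane separating the path from $I$. Hence $p_i\in P_{\Delta^\perp}(p_0)$ for all $i$.

Fix an integer $r\geqslant1$. The type of the subpath $x_i,\dots,x_{i+r}$ contains $\Delta$; call $i$ \emph{stable} if it equals $\Delta$. The hyperplanes separating this subpath from $I$ are those separating $p_i$ from its gate in the convex hull of the subpath, and this gate is within $\lambda r$ of $x_i$. So if $i$ is stable, then $x_i$ is within $\lambda r$ of $P_\Delta(p_i)$, which is a fibre of $P_\Delta(p_0)\times P_{\Delta^\perp}(p_0)$.

We claim that $|\varphi_I(x_i)-\varphi_I(x_j)|=O(r)$ for stable $i,j$. Bounded parabolic subcomplexes have uniformly bounded diameter. If $P_{\Delta^\perp}(p_0)$ is bounded, then $d(p_i,p_j)=O(1)$. If $P_\Delta(p_0)$ is bounded, then $\varphi_I(x_i)\leqslant d(p_i,x_i)=O(r)$, and likewise for $j$. Otherwise Lemma~\ref{lem:jump} applies.

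Cut the parts of the path before the first and after the last stable index into blocks of $r$ steps, leaving $O(r)$ steps over. If no index is stable, cut the whole path in this way. Each block has larger type, so by induction it changes $\varphi_I$ by at most $\delta r/2+c'$, with $c'$ independent of $r$. The total change is at most $(n/r)(\delta r/2+c')+O(r)$. Now fix $r\geqslant2c'/\delta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:two}]
Suppose that $S$ is not convex-cocompact in $X_2$. Then there are $x_1,x_2\in\Omega$ for which $\rho=\max\{d(y,\Omega)\mid y\in I(x_1,x_2)\}$ is arbitrarily large. Asymptotic notation will refer to $\rho\to\infty$.

Let $y_0$ attain the maximum and let $s\in\Omega$ be nearest to $y_0$. Every hyperplane separating $s$ from $y_0$ separates $s$ from $x_1$ or from $x_2$. So for some $x\in\{x_1,x_2\}$ the point $y=m(s,y_0,x)$ satisfies $\rho':=d(s,y)\geqslant\rho/2$. Take $I=I(s,y)$ and $\varphi=\varphi_I$. Since $I\subseteq I(s,y_0)$, we have $\varphi(u)=d(\pi_I(u),s)$ for all $u$. In particular $\varphi(s)=0$ and $\varphi(x)=\rho'$.

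The interval $I(s,x)$ lies within $\rho$ of $I(y_0,x)\subseteq I(x_1,x_2)$, and hence within $2\rho$ of $\Omega$. Follow a geodesic from $s$ to $x$ by points of $\Omega$ at distance at most $2\rho$ from it. By Lemma~\ref{lem:sub}, $\varphi$ changes by $o(\rho)$ at each step. We thus find $u\in\Omega$ within $2\rho$ of $I(s,x)$ such that
\begin{equation}\label{eq:mid}
\rho'/3\leqslant\varphi(u)\leqslant2\rho'/3.
\end{equation}

Put $p=\pi_I(u)$ and $q=m(s,u,x)$, so that $d(u,q)\leqslant2\rho$. A hyperplane separating $p$ from $q$ crosses every hyperplane separating $p$ from $y$, because $s,q,y,x$ lie in the four quadrants. Let $\Delta$ be the set of labels of hyperplanes of the first kind. Then $q\in P_\Delta(p)$ and $y\in P_{\Delta^\perp}(p)$. The latter subcomplex is unbounded, as $d(p,y)\geqslant\rho/6$.

If $P_\Delta(p)$ is bounded, then $d(s,u)=O(\rho)$, and Lemma~\ref{lem:sub} gives $\varphi(u)=o(\rho)$. Otherwise $s$ and $u$ lie within $2\rho$ of a product region. Lemma~\ref{lem:jump} then provides points $s_0,u_0\in\Omega$ within $O(\rho)$ of $s,u$ with $|\varphi(s_0)-\varphi(u_0)|\leqslant c$. Applying Lemma~\ref{lem:sub} to the pairs $s,s_0$ and $u,u_0$, we again get $\varphi(u)=o(\rho)$. Both cases contradict \eqref{eq:mid}.
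\end{proof}

\section{A hierarchy adapted to a finite extension}\label{sec:hier}
Let $G$ be virtually compact special, and let $H\lhd G$ be a finite index subgroup with a special structure $X$. Precomposing the embedding of $H$ with conjugation by $g\in G$ gives another special structure $X^g$. Geometric terms refer to $X$ unless stated otherwise.

Call $L\leqslant H$ \emph{admissible} if it is convex-cocompact in every $X^g$. Admissibility is preserved by finite intersections, commensurability within $H$, and conjugation in $G$. Let $\cA_0$ be the class of abelian admissible subgroups. Let $\cA_{n+1}$ consist of the admissible subgroups having a finite index subgroup that acts on a tree with all vertex stabilizers in $\cA_n$. The classes $\cA_n$ increase with $n$, and each is closed under conjugation and under taking admissible subgroups.

\begin{thm}\label{thm:hier}
The group $H$ belongs to $\cA_n$ for some $n$.
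\end{thm}

\subsection{Central irreducible elements}
Consider the irreducible elements of $H$ which are not proper powers in $H$ and are central in the stabilizer of some parabolic subcomplex. No non-trivial element of $A$ is conjugate to its inverse, so we can pick one of $z,z^{-1}$ for each of them in a conjugation invariant way. Call the resulting set $\cF$. The centre of the stabilizer of a parabolic subcomplex is convex-cocompact, so it contains finitely many elements of $\cF$ and is virtually generated by them. Thus $\cF$ consists of finitely many conjugacy classes. Distinct elements of $\cF$ are not proportional.

\begin{lemma}\label{lem:N}
There is an $H$-equivariant choice of cores $N(z)$ of $C_H(z)$, for $z\in\cF$, such that:
\begin{itemize}
\item[(a)] $N(z)$ contains every axis of $z$ in $X$, and it meets $N(z')$ if $z'$ commutes with $z$;
\item[(b)] if $z'\in\zz(z)\cap\cF$, then $N(z)\subseteq N(z')$;
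\item[(c)] if $s\in H$ is irreducible and has an axis through $y\in X$, then $\zz(s)$ is virtually generated by $s$ and elements $z\in\cF$ with $y\in N(z)$.
\end{itemize}
Each vertex lies in a uniformly bounded number of the $N(z)$.
\end{lemma}
\begin{proof}
Let $N_0(z)$ be the union of the axes of $z$ and of the parabolic subcomplexes whose stabilizers have $z$ in their centre. Let $N(z')$ be the convex hull of the union of the $N_0(z)$ with $z'\in\zz(z)$. The pairs (parabolic subcomplex, central element of its stabilizer lying in $\cF$) form finitely many $H$-orbits. So do the pairs $(z,z')$ in $\cF$ with $z'\in\zz(z)$. Hence $C_H(z')$ acts cocompactly on this union. Being convex-cocompact, it also acts cocompactly on the hull. The last assertion follows, and (b) is immediate.

If $z'$ commutes with $z$, then it preserves $N(z)$, which therefore contains an axis of $z'$. This proves (a). In (c), let $\Delta$ be the support of $y^{-1}sy$ and let $K$ be the stabilizer of $P_{\Delta^\perp}(y)$. Then $C_H(s)\sim\gen s\times K$, so $\zz(s)\sim\gen s\times Z(K)$.
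\end{proof}

We next pass to a finite index subgroup. Suppose that an axis of $z\in\cF$ crosses hyperplanes $w$ and $hw$, where $h\in H$, in opposite directions relative to their orientations. Then $h\notin\gen z\,\mathrm{Stab}_H(w)$. By Proposition~\ref{prop:known}(c), some finite index subgroup $H_1\leqslant H$, normal in $G$, satisfies $h\notin H_1\gen z\,\mathrm{Stab}_H(w)$. No element of $\gen z w$ is then in the $H_1$-orbit of an element of $\gen z hw$. Up to conjugacy and the action of $\gen z$ there are finitely many such conditions, so one $H_1$ works for all of them.

Replace $H$ by $H_1$, and each $z\in\cF$ by its least positive power in $H_1$. This affects neither Lemma~\ref{lem:N} nor the statement of Theorem~\ref{thm:hier}. Call the $H$-orbits of hyperplanes \emph{colours}. We have arranged that:
\begin{equation}\label{eq:mono}
\text{an axis of $z\in\cF$ crosses all hyperplanes of one colour in one direction.}
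\end{equation}

For $w\in\ell(z)$, let $w^+$ be the halfspace containing the attracting end of an axis of $z$, and let $w^-$ be its complement. The hyperplanes $z^jw$ are disjoint, and $zw^+\subsetneq w^+$. Applying Lemma~\ref{lem:par}(b) to the hull of an axis, we get a constant $k$ with the following property.
\begin{itemize}
\item[(O)] If $B\leqslant H$ acts on a convex subcomplex $Y$ with at most $m$ orbits of vertices, and both $w$ and $z^{km}w$ cross $Y$, then $B$ contains a power of $z$.
\end{itemize}
Apply this to the sides of carriers and to the complexes $N(z')$. We obtain $\kappa\geqslant1$ such that, for all $z,z'\in\cF$ and $w\in\ell(z)$:
\begin{itemize}
\item[(O1)] a hyperplane crossing both $w$ and $z^\kappa w$ is $z$-invariant and crosses $N(z)$;
\item[(O2)] if both $w$ and $z^\kappa w$ cross $N(z')$, then $z$ and $z'$ commute.
\end{itemize}
In (O1) we used that both sides of the carrier contain axes of $z$.

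\subsection{Adjoining long powers}
Choose $R$ such that each $N(z)$ lies within $R$ of the union of the axes of $z$, and put $\nu=3\kappa+R\dim X$. A positive power $t$ of $z\in\cF$ is \emph{long} for a convex subcomplex $Y$ if
\[Y\subseteq(t^{-1}z^\nu w)^+\cap(z^{-\nu}w)^-\quad\text{for some }w\in\ell(z).\]
A \emph{configuration} consists of:
\begin{itemize}
\item a convex-cocompact subgroup $B\leqslant H$ with a core $Y$;
\item a $B$-invariant set $\cE\subseteq\cF$ such that $N(z)$ meets $Y$ for all $z\in\cE$;
\item a $B$-equivariant choice of powers $t_z$ of the elements $z\in\cE$, each long for $Y$.
\end{itemize}
Its \emph{group} is $S=\gen{B,\ t_z\ (z\in\cE)}$. Note that $\cE$ consists of finitely many $B$-orbits.

\begin{prop}\label{prop:comb}
Let $S$ be the group of a configuration, and let $E=\gen{t_z\mid z\in\cE}$.
\begin{itemize}
\item[(a)] $E$ is the right angled Artin group on the generators $t_z$, in which $t_z$ and $t_{z'}$ commute when $z$ and $z'$ do. Moreover $S=E\rtimes B$, and $S$ is convex-cocompact.
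\item[(b)] If $S$ virtually contains $\zz(z)$ for all $z\in\cE$ and $\zz(b)$ for all irreducible $b\in B$, then $S$ is admissible.
\end{itemize}
\end{prop}
\begin{proof}
Choose hyperplanes $w_z\in\ell(z)$ witnessing that $t_z$ is long. An element of $B\cap C_H(z)$ preserves $Y$, so it cannot translate along $\ell(z)$ and must fix each hyperplane of $\ell(z)$. The choice can therefore be made $B$-equivariantly. Call the elements $t_z^{\pm1}$ \emph{letters}, and define halfspaces
\[\hs_{t_z}(j)=(z^jw_z)^+,\qquad \hs_{t_z^{-1}}(j)=(t_z^{-1}z^{-j}w_z)^-.\]
They decrease as $j$ increases, and a letter $\tau$ maps the complement of $\hs_{\tau^{-1}}(-j)$ onto $\hs_\tau(j)$. Replace $Y$ by the hull of its $R$-neighbourhood. Then $Y$ meets an axis of each $z\in\cE$ and misses every $\hs_\tau(-3\kappa)$.

Two letters are \emph{orthogonal} if they come from distinct commuting elements of $\cE$. Orthogonal letters preserve each other's halfspaces.

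\smallskip\noindent\emph{Step 1: if $\sigma\neq\tau$ are not orthogonal, then $\hs_\sigma(-\kappa)\cap\hs_\tau(-\kappa)=\emptyset$.}
This is clear if $\sigma=\tau^{-1}$. Otherwise $\tau$ and $\sigma$ come from non-commuting elements $z$ and $z'$. Since $N(z')$ meets $Y$, (O2) gives
\begin{equation}\label{eq:miss}
N(z')\cap\hs_\tau(-2\kappa)=\emptyset,\quad\text{and symmetrically}\quad N(z)\cap\hs_\sigma(-2\kappa)=\emptyset.
\end{equation}
So neither of $\hs_\sigma(-\kappa)$ and $\hs_\tau(-\kappa)$ contains the other, and both miss $Y$. If they meet, their boundaries must cross. The hyperplane $u=\partial\hs_\sigma(-\kappa)$ crosses $N(z')$, so it then crosses both $\partial\hs_\tau(-2\kappa)$ and $\partial\hs_\tau(-\kappa)$. By (O1) it crosses $N(z)$, contrary to \eqref{eq:miss}.

\smallskip\noindent\emph{Step 2: ping-pong.}
Let $e=\tau_1\cdots\tau_m$ be a non-empty reduced word in the abstract right angled Artin group. Call a letter \emph{terminal} if it can be shuffled to the end of $e$. We claim that, for $0\leqslant j\leqslant\kappa$ and $U\subseteq X$,
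\begin{equation}\label{eq:pp}
\text{if $U$ misses $\hs_{\sigma^{-1}}(-j)$ for all terminal $\sigma$, then $eU\subseteq\hs_{\tau_1}(j)$.}
\end{equation}
We must show that $\tau_2\cdots\tau_mU$ misses $\hs_{\tau_1^{-1}}(-j)$. This is clear if $\tau_2,\dots,\tau_m$ are all orthogonal to $\tau_1$. Otherwise let $\tau_i$ be the first one that is not; then $\tau_i\ne\tau_1^{-1}$. By induction $\tau_i\cdots\tau_mU\subseteq\hs_{\tau_i}(j)$. This halfspace misses $\hs_{\tau_1^{-1}}(-j)$ by Step 1, and $\tau_2\cdots\tau_{i-1}$ preserves the latter. This proves \eqref{eq:pp}.

Let $D$ be the complement of the union of all the $\hs_\tau(0)$. It is convex and $B$-invariant, and it contains $Y$. By \eqref{eq:pp}, every non-empty reduced word moves $D$ off itself. So $E$ is as stated, $S=E\rtimes B$, and $B$ is the stabilizer of $D$ in $S$.

Suppose that $y\in\hs_\tau(0)$ is adjacent to $D$. Then $\tau^{-1}y$ lies in $\hs_{\tau^{-1}}(-\kappa)\setminus\hs_{\tau^{-1}}(0)$. It avoids every other $\hs_\sigma(0)$: by Step 1 if $\sigma$ is not orthogonal to $\tau$, and by invariance if it is. Hence $y\in\tau D$. As $X$ is connected, the translates $eD$, $e\in E$, partition $X$.

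\smallskip\noindent\emph{Step 3: convex-cocompactness.}
Let $\widehat Y$ be the hull of $SY=EY$. Let $\mathcal U$ be the set of hyperplanes which cross $Y$ or belong to $\ell(z)$ for some $z\in\cE$. The union of $Y$ with the axes of elements of $\cE$ that meet it has connected $E$-orbit. So every hyperplane crossing $\widehat Y$ has the form $eu$ with $e\in E$ and $u\in\mathcal U$. Take $e$ as short as possible, and suppose that $e\neq1$.

If $\sigma=t_z^{\pm1}$ is terminal in $e$, then $\sigma u\notin\mathcal U$. Thus $u\notin\ell(z)$ and $u$ is not $z$-invariant. It follows that $u$ crosses either $Y$ or some $N(z')$, where $z'\in\cE$ does not commute with $z$. By \eqref{eq:miss}, the carrier of $u$ is not contained in $\hs_{\sigma^{-1}}(-\kappa)$. By (O1) it therefore misses $\hs_{\sigma^{-1}}(0)$. Now \eqref{eq:pp} shows that $eu$ does not cross $D$.

Hence, for $y\in\widehat Y\cap D$, each hyperplane separating $y$ from $Y$ lies in some $\ell(z)$ with $z\in\cE$. Consider a family of disjoint such hyperplanes. If the one farthest from $Y$ belongs to $\ell(z)$, then they all do, since an axis of $z$ meets $Y$. Only finitely many hyperplanes of $\ell(z)$ cross $D$: there are finitely many $\gen z$-orbits of them, and by (O1) each lies between two of the $z^jw_z$. As $\cE$ has finitely many $B$-orbits, $d(y,Y)$ is bounded. So $S$ acts cocompactly on $\widehat Y$, which proves (a).

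\smallskip\noindent\emph{Step 4: admissibility.}
Fix $g\in G$. Call $s\in S$ \emph{tame} if each of its $X^g$-components has a power in $S$. By Theorem~\ref{thm:two}, it suffices to show that all elements of $S$ are tame. Tameness is unaffected by taking powers or conjugating in $S$, and a product of commuting tame elements is tame. So the hypothesis makes all letters and all elements of $B$ tame, and we need only consider $s\in S$ irreducible in $X$.

Conjugating, we may assume that an axis of $s$ passes through some $y\in D$. From $y$ to $sy$ it visits the tiles $D,\tau_1D,\dots,\tau_1\cdots\tau_mD=sD$, for some letters $\tau_i$. Thus $s=\tau_1\cdots\tau_mb$ with $b\in B$, and each hyperplane $\tau_1\cdots\tau_{i-1}\partial\hs_{\tau_i}(0)$ belongs to $\ell(s)$.

We claim that any $z_0\in\cF$ commuting with $s$ commutes with $\tau_1,\dots,\tau_m$, and hence with $b$. By induction on $i$, it is enough to show that $z_0$ commutes with $e\tau e^{-1}$ whenever $e\in E$ and $e\partial\hs_\tau(0)\in\ell(s)$. Conjugating $s$ and $z_0$, we may take $e=1$. By \eqref{eq:pp} and Step 1, each $E$-translate of $Y$ lies either inside $\hs_\tau(\kappa)$ or outside $\hs_\tau(-\kappa)$, according to whether or not $\tau$ can be shuffled to the front of the translating word. Take $y_0\in Y$. For all large $n$, the hyperplane $\partial\hs_\tau(0)$ separates the points $s^{-n}y_0$ and $s^ny_0$ of $EY$. Hence so does $\partial\hs_\tau(\kappa)$, which therefore also belongs to $\ell(s)$. Since $N(z_0)$ is $s$-invariant, it is crossed by both hyperplanes. The claim now follows from (O2).

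Let $Z=\gen{\cF\cap\zz(s)}$ and $M=C_H(Z)$. Then $M$ contains $C_H(s)$, the $\tau_i$ and $b$, and $Z\leqslant Z(M)\leqslant\zz(s)$. By Lemma~\ref{lem:N}(c), $Z(M)$ has corank at most $1$ in $\zz(s)$. Both groups are convex-cocompact in $X^g$. So all $X^g$-components of $s$, with at most one exception, have a power in $Z(M)$.

Let $c$ be a component with a power in $Z(M)$. The description of the centralizer of $c$ gives a homomorphism $\lambda\colon M\to\Z$ such that $\lambda(h)\neq0$ exactly when $c$ is proportional to an $X^g$-component of $h$. Since $\lambda(s)\ne0$, the map $\lambda$ is non-zero on one of the tame elements $\tau_1,\dots,\tau_m,b$. Thus $c$ has a power in $S$. The exceptional component, if there is one, then also has a power in $S$, because $s\in S$.
\end{proof}

\subsection{Cutting a configuration}
A configuration is \emph{full} if $\cE$ consists of all $z\in\cF$ such that $N(z)$ meets $Y$ and no power of $z$ lies in $B$. The group of a full configuration is admissible, by Lemma~\ref{lem:N}(b),(c) and Proposition~\ref{prop:comb}(b).

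Fix a colour. Counting crossings of hyperplanes of this colour with signs gives a \emph{height} $\eta\colon X\to\Z$ and a homomorphism $\eta\colon H\to\Z$, with $\eta(hx)=\eta(h)+\eta(x)$. Hyperplanes of one colour are disjoint, so $\eta$ is constant on each side of the carrier of such a hyperplane.

\begin{lemma}\label{lem:cut}
Let $S$ be the group of a full configuration with core $Y$. Some finite index subgroup of $S$ acts on a tree so that each vertex stabilizer is conjugate to the group of a full configuration with core $Y'\subseteq Y$, and $\eta$ is bounded on $Y'$. If $\eta$ is bounded on $Y$, we can arrange that it is constant on each $Y'$.
\end{lemma}
\begin{proof}
Call $z\in\cF$ \emph{internal} if it has a power in $B$. Then $Y$ contains an axis of $z$, so there are finitely many $B$-orbits of internal elements. If $\eta$ is bounded on $Y$, then $\eta(B)=0$ and we put $n=1$. Otherwise let $n$ be a positive integer such that, for each internal $z$ with $\eta(z)\neq0$, we have $n\in\eta(B\cap\gen z)$ and $n\geqslant2\nu|\eta(z)|$. Put $B_0=B\cap\eta^{-1}(2n\Z)$.

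Cut $Y$ along the hyperplanes of the given colour which lie between heights $jn$ and $jn+1$, for $j\in\Z$. Let $T$ be the dual tree. A vertex $v$ of $T$ corresponds to a convex piece $Y_v$, on which $\eta$ takes at most $n$ values. Its stabilizer $B_v\leqslant B_0$ acts on $Y_v$ with at most $|B_0\backslash Y|$ orbits of vertices. If $N(z)$ meets $Y$, let $T_z$ be the subtree spanned by those $v$ for which $N(z)$ meets $Y_v$.

We now choose powers $t_z\in B_0$ of the internal elements, $B_0$-equivariantly.

Suppose first that $\eta(z)\neq0$. Let $t_z$ be the positive power with $|\eta(t_z)|=2n$. By \eqref{eq:mono}, the hyperplanes of our colour in $\ell(z)$ form a chain $(w_j)_{j\in\Z}$ with consecutive heights. The element $z$ shifts it by $|\eta(z)|$ and $t_z$ shifts it by $2n$. So $t_z$ has translation length $2$ on $T$. Each $Y_v$ lies between $w_a$ and $w_{a+n}$ for some $a$. Thus $t_z$ is long for $Y_v$, as witnessed by $z^\nu w_{a+n}$.

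Suppose next that $\eta(z)=0$. By \eqref{eq:mono}, no hyperplane of our colour lies in $\ell(z)$, so the powers of $z$ in $B_0$ are elliptic in $T$. Put $t_z=z^r$, where $r$ is large, is the same for all such $z$, and satisfies $z^r\in B_0$. If $B_v$ contains a power of $z$, then $Y_v$ contains an axis of $z$, and so $t_z\in B_v$. If not, then (O) bounds the number of $\gen z$-translates of any $w\in\ell(z)$ that cross $Y_v$, uniformly in $v$. So $t_z$ is long for $Y_v$ once $r$ is large enough.

The powers $t_z$ with $z\in\cE$ remain long for each $Y_v$. Consequently
\[S_v=\gen{B_v,\ t_z\ (z\in\cE\text{ or $z$ internal},\ v\in T_z)}\]
is the group of a full configuration with core $Y_v$. It remains to find a tree with these stabilizers.

If $z,z'\in\cE$ commute, then $T_z\cap T_{z'}\neq\emptyset$, by Lemma~\ref{lem:N}(a) and the Helly property. By Proposition~\ref{prop:comb}(a), $E$ is therefore the fundamental group of the tree of groups over $T$ which assigns to a cell $a$ the group $E_a=\gen{t_z\mid z\in\cE,\ a\subseteq T_z}$. The finite index subgroup $S_0=E\rtimes B_0$ of $S$ acts on the Bass--Serre tree $T^+\supseteq T$. Here $T$ is a strict fundamental domain for $E$, and the stabilizer of $v\in T$ is $E_v\rtimes B_v$.

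Identify the vertices $gv$ and $gt_zv$ of $T^+$, for all $g\in S_0$, all internal $z$ and all $v\in T_z$. Let $T'$ be the simplicial graph whose vertices are the resulting classes, two classes being adjacent if they contain adjacent vertices. Identified vertices are at even distance, so $T^+\to T'$ maps edges to edges.

The geodesic $[v,t_zv]$ lies in the $t_z$-invariant tree $T_z$. It runs from $v$ to the fixed set or the axis of $t_z$, follows the axis for two edges in the second case, and ends with the $t_z$-translate of the reverse of its first part. Its image in $T'$ is thus a null-homotopic loop. So a lift of $T^+\to T'$ to the universal cover of $T'$ is constant on classes, and it gives a section of the covering. Hence $T'$ is a tree.

Finally, each generating identification involving a vertex $v\in T$ identifies it with some $gt_z^{\pm1}v$, where $g\in E_v\rtimes B_v$ and $v\in T_z$. The class of $v$ is therefore $S_vv$, and its stabilizer is $S_v$.
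\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hier}]
The group $H$ is the group of the full configuration with $Y=X$, $B=H$ and $\cE=\emptyset$. Apply Lemma~\ref{lem:cut} twice for each of the finitely many colours. We reach full configurations in which $Y$ is a vertex $y$, $B=1$, and $\cE=\{z\in\cF\mid y\in N(z)\}$. These sets $\cE$ have uniformly bounded size.

Call $\cE'\subseteq\cE$ \emph{closed} if it contains $\zz(z)\cap\cF$ for each $z\in\cE'$. The set $\cE$ is closed by Lemma~\ref{lem:N}(b). For closed $\cE'$, the group $E(\cE')=\gen{t_z\mid z\in\cE'}$ is admissible by Lemma~\ref{lem:N}(c) and Proposition~\ref{prop:comb}(b). It suffices to show by induction that $E(\cE')\in\cA_{|\cE'|}$.

We may assume that $E(\cE')$ is not abelian. Among the elements of $\cE'$ that do not centralize $\cE'$, choose $z$ with $C_H(z)$ minimal. Put
\[\mathcal C=\{z'\in\cE'\mid C_H(z')=C_H(z)\},\qquad\mathcal S=\cE'\cap C_H(z).\]
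The set $\mathcal S$ is closed. No $z'\in\cE'$ has $C_H(z')\subsetneq C_H(z)$: by minimality such an element would centralize $\cE'$, and then so would $z$. Hence $\cE'\setminus\mathcal C$ is closed too. Both are proper subsets of $\cE'$, and
\[E(\cE')=E(\cE'\setminus\mathcal C)*_{E(\mathcal S\setminus\mathcal C)}E(\mathcal S).\]
This completes the induction.
\end{proof}

\section{Cohomological goodness of centralizers}\label{sec:good}
We begin with a finiteness lemma, proved by a standard use of Smith theory.

\begin{lemma}\label{lem:fg}
Let $F$ be a group of type $\mathrm{FP}$, let $p$ be a prime, and let $\xi$ be an automorphism of $F$ with $\xi^p=1$. Then the fixed subgroup $C$ of $\xi$ is finitely generated.
\end{lemma}
\begin{proof}
Let $\Pi=F\rtimes P$, where $P$ has order $p$ and a generator acts as $\xi$. The normalizer of $P$ is $P\times C$. The group $\Pi$ acts on a finite-dimensional contractible complex so that $F$ acts freely. The singular set is the disjoint union of the fixed sets of the subgroups of order $p$, and these are $\Fp$-acyclic. Equivariant homology now shows that, for a fixed large $n$, the map $H_n(P\times C,V)\to H_n(\Pi,V)$ is injective for all $\Fp\Pi$-modules $V$. This is the homological form of \cite[Cor.~X.7.4]{Brown}.

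Take $V=\Fp[\Pi/P]$ and any set $J$. Since $\Pi$ is of type $\mathrm{FP}_\infty$, its homology commutes with products. Hence $H_n(P\times C,V^J)\to H_n(P\times C,V)^J$ is injective. As a $(P\times C)$-module, $V$ has the direct summand $\Fp C$, on which $P$ acts trivially. By the K\"unneth formula and the equality $H_n(P,\Fp)=\Fp$, the map $H_0(C,(\Fp C)^J)\to\Fp^J$ is injective. In other words, the augmentation ideal $\mathfrak a$ of $\Fp C$ satisfies $\mathfrak a\cdot(\Fp C)^J=\mathfrak a^J$. Taking $J=\mathfrak a$ shows that $\mathfrak a$ is finitely generated, and hence so is $C$.
\end{proof}

We keep $G$ and $H$ as in Section~\ref{sec:hier}.

\begin{prop}\label{prop:good}
Let $x\in G$ have finite order and let $L\leqslant H$ be admissible.
\begin{itemize}
\item[(a)] If $x$ normalizes $L$, then $x^L$ is separable in $G$.
\item[(b)] $C_L(x)$ is of type $\mathrm{FP}$, cohomologically good, and fully separable in $G$.
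\end{itemize}
\end{prop}
\begin{proof}
We use induction on the order of $x$, for all $L$ at once. For $x=1$ see Proposition~\ref{prop:known}. Otherwise let $p$ be a prime dividing the order of $x$, and put $y=x^p$ and $C=C_H(x)$.

\smallskip\noindent\emph{Step 1: proof of \textup{(a)}.}
By induction, $F=C_L(y)$ is of type $\mathrm{FP}$, good and fully separable. Conjugation by $x$ is an automorphism $\xi$ of $F$ with $\xi^p=1$. Proposition~\ref{prop:prime}, applied to $F\rtimes\Z/p$, shows that $\{f\xi(f)^{-1}\mid f\in F\}$ is separable in $F$. It is then separable in $G$, and so is its translate $x^F$.

Next we show that $C_{\ol L}(y)=\ol F$. Let $g\in C_{\ol L}(y)$ and let $N\lhd G$ have finite index. Write $g=lg'$ with $l\in L$ and $g'\in\ol{L\cap N}$. Then $l^{-1}yl=g'yg'^{-1}$ lies in the closure of $y^{L\cap N}$, and this set is separable by induction. So $l\in F(L\cap N)$ and $g\in F\ol N$. As $N$ is arbitrary, $g\in\ol F$.

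Now suppose that $x'=gxg^{-1}\in G$ for some $g\in\ol L$. By (a) for $y$, we have $x'^p=lyl^{-1}$ with $l\in L$. Then $l^{-1}g\in\ol F$, so $l^{-1}x'l\in\ol{x^F}\cap G=x^F$. Hence $x'\in x^L$.

\smallskip\noindent\emph{Step 2: for each admissible $L$, the group $C_L(x)$ is finitely generated and the set $CL$ is separable.}
The group $L_x=\bigcap_ix^iLx^{-i}$ is admissible and normalized by $x$. The fixed subgroup of $x$ in $C_{L_x}(y)$ is $C_L(x)$, so Lemma~\ref{lem:fg} gives the first claim.

Let $h\in H\cap\ol{CL}$, and choose $c\in\ol C\cap h\ol L$. Since $c$ commutes with $x$, it lies in the closure of each of the cosets $x^i(hL)x^{-i}$. By Lemma~\ref{lem:WZ}, these cosets have non-empty intersection $kL_x$, and $c=kl$ for some $l\in\ol{L_x}$. Then $k^{-1}xk=lxl^{-1}$. By Step 1 this equals $l_0xl_0^{-1}$ for some $l_0\in L_x$. Thus $kl_0\in C\cap hL$, and $h\in CL$.

\smallskip\noindent\emph{Step 3: proof of \textup{(b)}.}
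By Theorem~\ref{thm:hier}, $L\in\cA_n$ for some $n$, and we use a second induction on $n$. If $n=0$, then $L$ is finitely generated abelian and fully separable, and (b) is clear.

Let $n>0$. Statement (b) is unaffected by passing to a finite index subgroup of $L$. So we may assume that $L$ acts without inversions on a tree $T$, with all vertex and edge stabilizers in $\cA_{n-1}$. By Step 2, $K=C_L(x)$ is finitely generated, so it acts cocompactly on a subtree $T_0$. By the second induction, the vertex and edge stabilizers in $K$ are of type $\mathrm{FP}$, good and fully separable. In particular, $K$ is of type $\mathrm{FP}$.

To prove full separability, let $K_1\lhd K$ have finite index. There is a finite index subgroup $N\lhd G$ with $N\cap K_v\leqslant K_1$ for all vertices $v$ of $T_0$. Put $L'=L\cap N$ and $K'=K\cap N$. Then $K_1\cap K'$ contains the kernel of the natural map $\theta\colon K'\to\pi_1(K'\backslash T_0)$, since this kernel is generated by the vertex stabilizers.

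For each cell $a$ of $T_0$, the set $K'L'_a=CL'_a\cap L'$ is separable by Step 2. Hence there is a finite index subgroup $L''\leqslant L'$, containing $K'$, such that the finite graph $K'\backslash T_0$ embeds in $L''\backslash T$. A connected graph retracts onto any connected subgraph, so $\theta$ extends to $L''$. Thus $K_1\cap K'$ is the intersection of $K'$ with a finite index subgroup of $L''$. Now $K'=C\cap L'$ is separable, because centralizers in a residually finite group are separable, and $L$ is fully separable. So $K_1\cap K'$ is separable, and therefore so is $K_1$.

To prove goodness, let $V$ be a finite $K$-module and let $\alpha\in H^q(K,V)$. We must kill $\alpha$ on a finite index subgroup. This is always possible for $q=1$, so let $q\geqslant2$. The vertex groups are good and fully separable, and they form finitely many conjugacy classes. So there is a finite index normal subgroup $K_2$ of $K$ such that $\alpha$ vanishes on all its vertex stabilizers in $T_0$. By the Mayer--Vietoris sequence, $\alpha|_{K_2}$ is the image of a family of classes of degree $q-1\geqslant1$ on finitely many edge groups of $K_2$. These groups are good and fully separable too. So the family vanishes on all edge stabilizers of some finite index normal subgroup $K_3$ of $K_2$. By naturality of the sequence, $\alpha|_{K_3}=0$.
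\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:torsion}]
Apply Proposition~\ref{prop:good} with $L=H$. The class $x^G$ is a finite union of conjugates of $x^H$, and $C_H(x)$ has finite index in $C_G(x)$.
\end{proof}

\section{Proof of the main result}\label{sec:proof}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
Finite index subgroups of virtually compact special groups are virtually compact special. So it suffices to show that each element $x$ of such a group $G$ is conjugacy distinguished. By Theorem~\ref{thm:torsion}, we may assume that $x$ has infinite order.

Let $H\lhd G$ be a subgroup of finite index $m$ with a special structure. Put $y=x^m\in H$ and $C=C_G(y)$. By Lemma~\ref{lem:cent}, $C_H(y)$ is convex-cocompact, so $C$ is fully separable in $G$. The same lemma gives a finite index subgroup $Z\times P$ of $C$, where $Z$ is finitely generated abelian, $y\in Z$, and $P$ is compact special. Hence $C/\gen y$ is virtually compact special.

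The image of $x$ in $C/\gen y$ has finite order, so it is conjugacy distinguished by Theorem~\ref{thm:torsion}. Taking preimages, we see that $x^C\gen y$ is separable in $C$. The set $\{u\in C\mid u^m=y\}$ is also separable, since $C$ is residually finite. For $c\in C$ and $j\in\Z$ we have $(cxc^{-1}y^j)^m=y^{1+jm}$, which equals $y$ only when $j=0$. So the intersection of these two sets is $x^C$, and $x$ is conjugacy distinguished in $C$.

Since $H$ is hereditarily conjugacy separable by Proposition~\ref{prop:known}(a), Proposition~\ref{prop:CZ} shows that $x$ is conjugacy distinguished in $G$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Agol} I. Agol, \emph{The virtual Haken conjecture} (with an appendix by I. Agol, D. Groves and J. Manning), Doc. Math. 18 (2013).
\bibitem{AM} Y. Antol\'in, A. Minasyan, \emph{Tits alternatives for graph products}, J. Reine Angew. Math. 704 (2015).
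\bibitem{BBKL} M. Bestvina, K. Bromberg, A. Kent, C. Leininger, \emph{Undistorted purely pseudo-Anosov groups}, J. Reine Angew. Math. 760 (2020).
\bibitem{BZ} M. Boggi, P. Zalesskii, \emph{Finite subgroups of the profinite completion of good groups}, arXiv:2406.08639.
\bibitem{Brown} K.S. Brown, \emph{Cohomology of groups}, Graduate Texts in Mathematics 87, Springer, 1982.
\bibitem{CM} P.-E. Caprace, A. Minasyan, \emph{On conjugacy separability of some Coxeter groups and parabolic-preserving automorphisms}, Illinois J. Math. 57 (2013).
\bibitem{CMu} P.-E. Caprace, B. M\"uhlherr, \emph{Reflection triangles in Coxeter groups and biautomaticity}, J. Group Theory 8 (2005).
\bibitem{Carvalho} A. Carvalho, \emph{On generalized (twisted) conjugacy separability of some extensions of groups}, arXiv:2501.18818.
\bibitem{CRZ} S. Chagas, \'A. del R\'io, P. Zalesskii, \emph{Arithmetic lattices of $\mathrm{SO}(1,n)$ and units of group rings}, arXiv:2302.09375.
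\bibitem{CZ} S. Chagas, P. Zalesskii, \emph{Bianchi groups are conjugacy separable}, J. Pure Appl. Algebra 214 (2010).
\bibitem{Crowe} G. Crowe, \emph{Conjugacy problem in virtual right-angled Artin groups}, arXiv:2412.10293.
\bibitem{Fio} E. Fioravanti, \emph{Coarse-median preserving automorphisms}, Geom. Topol. 28 (2024).
\bibitem{FLS} E. Fioravanti, I. Levcovitz, M. Sageev, \emph{Coarse cubical rigidity}, arXiv:2210.11418.
\bibitem{GJZ} F. Grunewald, A. Jaikin-Zapirain, P. Zalesskii, \emph{Cohomological goodness and the profinite completion of Bianchi groups}, Duke Math. J. 144 (2008).
\bibitem{Hagen} M. Hagen, \emph{Cocompactly cubulated crystallographic groups}, J. Lond. Math. Soc. 90 (2014).
\bibitem{Haglund} F. Haglund, \emph{Finite index subgroups of graph products}, Geom. Dedicata 135 (2008).
\bibitem{HW} F. Haglund, D.T. Wise, \emph{Special cube complexes}, Geom. Funct. Anal. 17 (2008).
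\bibitem{HW-Cox} F. Haglund, D.T. Wise, \emph{Coxeter groups are virtually special}, Adv. Math. 224 (2010).
\bibitem{Koberda} T. Koberda, \emph{Right-angled Artin groups and a generalized isomorphism problem for finitely generated subgroups of mapping class groups}, Geom. Funct. Anal. 22 (2012).
\bibitem{Malcev} A.I. Mal'cev, \emph{On homomorphisms onto finite groups}, Uchen. Zap. Ivanov. Gos. Ped. Inst. 18 (1958).
\bibitem{M12} A. Minasyan, \emph{Hereditary conjugacy separability of right angled Artin groups and its applications}, Groups Geom. Dyn. 6 (2012).
\bibitem{M17} A. Minasyan, \emph{On conjugacy separability of fibre products}, Proc. Lond. Math. Soc. 115 (2017).
\bibitem{M23} A. Minasyan, \emph{On double coset separability and the Wilson--Zalesskii property}, Bull. Lond. Math. Soc. 55 (2023).
\bibitem{MZ} A. Minasyan, P. Zalesskii, \emph{Virtually compact special hyperbolic groups are conjugacy separable}, Comment. Math. Helv. 91 (2016); arXiv:1504.00613.
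\bibitem{Reyes} E. Reyes, \emph{On cubulated relatively hyperbolic groups}, Geom. Topol. 27 (2023).
\bibitem{Serre} J.-P. Serre, \emph{Galois cohomology}, Springer, 1997.
\bibitem{Servatius} H. Servatius, \emph{Automorphisms of graph groups}, J. Algebra 126 (1989).
\bibitem{Shepherd} S. Shepherd, \emph{Imitator homomorphisms for special cube complexes}, arXiv:2107.10925.
\bibitem{Wise} D.T. Wise, \emph{Cubulating small cancellation groups}, Geom. Funct. Anal. 14 (2004).
\end{thebibliography}
\end{document}
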